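\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}

\newcommand\R{\mathbb R}
\newcommand\Z{\mathbb Z}
\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}
\newcommand\Sg{\mathbb S}
\newcommand\F{\mathcal F}
\newcommand\HH{\mathcal H}
\newcommand\CC{\mathcal C}
\newcommand\X{\mathcal X}
\newcommand\p{\mathbf p}
\newcommand\one{\mathbf 1}
\newcommand\la{\lambda}
\newcommand\La{\Lambda}
\newcommand\om{\omega}
\newcommand\Om{\Omega}
\newcommand\ka{\kappa}
\newcommand\eps{\varepsilon}
\newcommand\rk{\operatorname{rk}}
\newcommand\Dim{\operatorname{Dim}}
\newcommand\Sine{\operatorname{Sine}}
\newcommand\Cov{\operatorname{Cov}}
\renewcommand\Re{\operatorname{Re}}
\renewcommand\Im{\operatorname{Im}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

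\begin{document}

\title[The infinite Dyson model]{Spectral decomposition of the infinite Dyson model for all $\beta>0$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Olshanski's $q$-Jacobi processes describe infinitely many repelling particles on $q$-lattices and come with a complete system of eigenfunctions. We obtain a complete spectral decomposition for the basic continuous model, the equilibrium Dyson Brownian motion of infinitely many particles, at every inverse temperature $\beta>0$. This model is also the thermodynamic limit of the Calogero--Sutherland system.

The main result is a Fourier transform that maps $L^2(\Sine_\beta)$ unitarily onto the $L^2$ space of an explicit measure on the boundary of the Gelfand--Tsetlin graph. It diagonalizes both the dynamics and the translations. For rational $\beta$ the measure describes Haldane's quasiparticles with fractional statistics. For irrational $\beta$ it is built from a z-measure on the Thoma simplex.

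We deduce an exact formula for the space-time density correlations, previously known for rational $\beta$. We also prove the Forrester--Haldane asymptotic expansion of these correlations, smeared with a test function, for all $\beta$ and with explicit amplitudes.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Preliminaries}

Olshanski \cite{O25} constructed a Markov dynamics for infinitely many particles with a long-range repulsion depending on two Macdonald parameters. He also diagonalized it: the eigenfunctions are the big $q$-Jacobi symmetric functions. His particles live on $q$-lattices. He points out that in the continuum the space must be rescaled as the number of particles grows, and that the eigenpolynomials do not lift to the algebra of symmetric functions. Our aim is to diagonalize the basic continuous model in spite of this.

Fix $\beta>0$ and put $\theta=\beta/2$. Let $\mu_N$ be the circular $\beta$-ensemble, the probability measure on the torus $\T^N$ with density proportional to $\prod_{j<k}|u_j-u_k|^\beta$. Write $u_j=e^{i\xi_j/N}$ with $\xi_j\in(-\pi N,\pi N]$. Dyson's circular Brownian motion \cite{Dy,CL} is the $\mu_N$-reversible diffusion with generator
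\[
L_N=\sum_j\frac{\partial^2}{\partial\xi_j^2}+\frac\theta N\sum_{j\ne k}\cot\Big(\frac{\xi_j-\xi_k}{2N}\Big)\frac{\partial}{\partial\xi_j}.
\]
Up to a constant, $-L_N$ is conjugate to the Calogero--Sutherland Hamiltonian. Let $\Xi^N_t$ be the configuration $\{\xi_j\}$ of the stationary process. At a fixed time it converges to the $\Sine_\beta$ point process of intensity $1/2\pi$ \cite{KS,VV}. For a configuration $\Xi$ we write $\Xi(\psi)=\sum_{\xi\in\Xi}\psi(\xi)$.

We now describe the space of spectral parameters. The \emph{Thoma cone} $\CC$ consists of the triples $(a,b,d)$ such that
\[
a_1\ge a_2\ge\dots\ge0,\qquad b_1\ge b_2\ge\dots\ge0,\qquad \gamma:=d-\sum_i(a_i+b_i)\ge0 .
\]
It carries the product topology, in which the sets $\{d\le R\}$ are compact. The slice $d=1$ is the \emph{Thoma simplex}. To a point of $\CC$ we attach the following measure of mass $d$ on the line:
\[
\rho(ds)=\gamma\,\delta_0(ds)+\sum_i\one_{[0,a_i]}(s)\,ds+\theta^{-1}\sum_i\one_{[-\theta b_i,0]}(s)\,ds .
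\]
Let $\Om$ be the set of pairs $\om=(\om^+,\om^-)\in\CC\times\CC$ with $b_1^++b_1^-\le1$. The \emph{momentum} and the \emph{energy} of $\om$ are
\[
\ka(\om)=d^+-d^-,\qquad
E(\om)=\sum_\pm\Big(\theta\gamma^\pm+\sum_i a^\pm_i(a^\pm_i+\theta)+\theta\sum_i b^\pm_i(1-b^\pm_i)\Big).
\]
One may think of the $a_i^\pm$ as quasiparticles and of the $b_i^\pm$ as quasiholes, at the two ends of a Fermi sea.

\subsection{The main results}

\begin{theorem}[see Theorem \ref{thm4}]\label{thmA}
For every $\beta>0$, the processes $\Xi^N_t$ converge in finite-dimensional distributions to a reversible Markov process $\Xi_t$ with invariant law $\Sine_\beta$. There are a $\sigma$-finite measure $M$ on $\Om$ and a unitary operator
\[
\F:L^2(\Sine_\beta)\to L^2(\Om,M),
\]
given explicitly on a total set of vectors, which turns the semigroup of $\Xi_t$ into multiplication by $e^{-tE}$ and the translation by $r$ into multiplication by $e^{ir\ka}$.
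\end{theorem}

Theorem \ref{thm4} also shows that multiplication by any bounded continuous function on $\Om$ is a strong limit of functions of the commuting $N$-particle Hamiltonians. In this sense the infinite system is completely integrable: its joint spectrum is $\Om$, with multiplicity one.

To describe $M$ we need the probability measure $Z^0$ on the Thoma simplex recalled in section \ref{sec2.4}. It is the z-measure with Jack parameter $\theta$ at $z=0$. We define measures $m^p$ on $\CC$ as follows. The measure $m^0$ is the unit mass at the origin. The measure $m^1$ is the image of $(\theta x)^{-1}dx\,Z^0(d\sigma)$ under $(x,\sigma)\mapsto x\sigma$, where $x>0$. If $\theta=\mathsf b/\mathsf a$ in lowest terms and $p\ge1$, put $A=p\mathsf a$ and $B=p\mathsf b$. Then $m^p$ lives on the points with $\gamma=a_{A+1}=b_{B+1}=0$ and has density
\begin{equation}\label{dens}
\varrho(a,b)=C_p\,\frac{\prod_{i<i'}(a_i-a_{i'})^{2\theta}\prod_{j<j'}(b_j-b_{j'})^{2/\theta}}{\prod_{i,j}(a_i+\theta b_j)^2}\prod_{i=1}^A a_i^{\theta-1}\prod_{j=1}^B b_j^{1/\theta-1},
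\end{equation}
with the constant $C_p$ given in \eqref{Cp}. We shall see that the two definitions agree for $p=1$. Finally, put
\begin{gather*}
W(a,b,d)=e^{(\theta-1)\gamma/\theta}\prod_i(1+a_i/\theta)^{\theta-1}(1-b_i)^{1/\theta-1},\\
\X(\om)=\exp\Big(-2\theta\iint\frac{\rho^+(ds)\,\rho^-(ds')}{(\theta+s+s')^2}\Big).
\end{gather*}

\begin{theorem}\label{thmB}
The Plancherel measure is
\[
M=\sum_{p^+,\,p^-}\one_{\{b_1^++b_1^-<1\}}\,W(\om^+)\,W(\om^-)\,\X(\om)\;m^{p^+}(d\om^+)\,m^{p^-}(d\om^-).
\]
Here $p^\pm$ range over $\{0,1\}$ if $\beta$ is irrational, and over $\Z_{\ge0}$ if $\beta$ is rational. The summands are mutually singular.
\end{theorem}

Thus for rational $\beta$ the whole Hilbert space is exhausted by states in which quasiparticles and quasiholes occur in groups of $\mathsf a$ and $\mathsf b$. For irrational $\beta$ there are only four sectors, and three of them are infinite-dimensional.

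Let $\psi\in C_c^\infty(\R)$ be real. Put $\hat\psi(x)=\int\psi(\xi)e^{-ix\xi}d\xi$ and
\[
C(r,t)=\Cov\big(\Xi_t(\psi(\cdot+r)),\,\Xi_0(\psi)\big),\qquad R=|\theta t+ir|.
\]

\begin{theorem}\label{thmC}
Let $\beta>0$ be arbitrary.

{\rm(i)} We have $C(r,t)=\frac1{2\pi^2}\int_0^\infty|\hat\psi(x)|^2\cos(rx)\,S(x,t)\,dx$, where
\[
S(x,t)=\frac x\theta\int_{xb_1(\sigma)<1}W(x\sigma)\,e^{-tE(x\sigma,\,0)}\,Z^0(d\sigma).
\]

{\rm(ii)} There are functions $c_k(r,t)$ with the following properties. For every $L$ there is $K$ such that, as $R\to\infty$ with $t\ge0$,
\[
C(r,t)=\frac1{2\pi^2}\Re\sum_{k=0}^Ke^{ikr}c_k(r,t)+O(R^{-L}).
\]
Moreover,
\[
c_0=\frac{\hat\psi(0)^2}{\theta(\theta t-ir)^2}+O(R^{-3}),\qquad
c_k=\frac{k^2\mathsf A_k|\hat\psi(k)|^2+O(R^{-1})}{R^{4k^2/\beta}}\quad(k\ge1),
\]
where
\[
\mathsf A_k=\frac1{\theta^2}\,\frac{\prod_{j=1}^k\Gamma(j/\theta)^2}{\prod_{j=1}^{k-1}\Gamma(-j/\theta)^2}.
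\]
At $t=0$ and as $r\to+\infty$, the functions $r^2c_0$ and $r^{4k^2/\beta}c_k$ have complete asymptotic expansions in powers of $1/r$.
\end{theorem}

\subsection{Earlier work}

The equilibrium Dyson model for $\beta=2$ goes back to Spohn \cite{Sp}. It is a system of free fermions, and so its spectral decomposition is known. Infinite Dyson dynamics for other values of $\beta$ were constructed by Osada \cite{Os}, Tsai \cite{Ts}, Suzuki \cite{Su}, and Assiotis and Li \cite{AL}. These works do not give a spectral decomposition.

The quasiparticle picture is due to Haldane \cite{H94}. For rational $\beta$, Theorem \ref{thmC}(i) is the formula of Ha \cite{Ha} and of Lesage, Pasquier and Serban \cite{LPS}; see also \cite[ch.~13]{Fo}. Their starting point, which we share, is the expansion of the power sums in Jack polynomials. Such formulas involve finitely many quasiparticles, which is why they require $\beta$ to be rational. The same restriction appears in the recent work of Bourgade and Huang \cite{BH}. Jack expansions were also used by Gorbunov \cite{Go} to prove a central limit theorem for $\Sine_\beta$.

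The expansion in Theorem \ref{thmC}(ii) was predicted by Haldane \cite{H81} and Forrester. For even $\beta$ it follows from integral formulas (see \cite[ch.~13--14]{Fo}), and for rational $\beta$ it was read off from the formula of \cite{Ha}. The amplitudes for general $\beta$ were predicted by Gangardt and Kamenev \cite{GK} using replicas. For general $\beta$, Qu and Valk\'o \cite{QV} and Assiotis and Najnudel \cite{AN2} found probabilistic representations of the static correlations, and \cite{QV} and Dumaz and Malvy \cite{DM} proved decay bounds. As far as we know, the exponents had not been established for general $\beta$.

Like \cite{O25}, we work with stochastic links and their boundaries. However, we do not intertwine the dynamics for different $N$. We show that the \emph{Fourier transform} intertwines two chains of links, one on the torus and one on signatures. Both chains are degenerations of the chain behind \cite{O25}; see \cite{O21}. For $\beta=2$ this intertwining has a group-theoretic origin, and it underlies harmonic analysis on $U(\infty)$ \cite{O03}. The splitting into sectors is modelled on that of Kerov, Olshanski and Vershik \cite{KOV} for the infinite symmetric group. The summation over low-lying states in section \ref{sec6.3} is a rigorous version of an idea of Kitanine, Kozlowski, Maillet, Slavnov and Terras \cite{KK}.

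\subsection{Organization of the paper}

Section \ref{sec2} collects facts about Jack polynomials and the boundary $\Om$. Section \ref{sec3} proves the intertwining relation. In section \ref{sec4} we pass to the limit and obtain Theorem \ref{thmA}. Theorems \ref{thmB} and \ref{thmC} are proved in sections \ref{sec5} and \ref{sec6}.

\section{Generalities on Jack polynomials}\label{sec2}

\subsection{Partitions and signatures}

The \emph{content} of a box $(i,j)$ is $c=j-1-\theta(i-1)$. A box is \emph{neutral} if $c=0$. For irrational $\theta$ the only neutral box is $(1,1)$. For $\theta=\mathsf b/\mathsf a$ the neutral boxes are $(1+k\mathsf a,1+k\mathsf b)$, $k\ge0$. The \emph{rank} $\rk\la$ of a partition $\la$ is the number of its neutral boxes. With products taken over the boxes of $\la$, put
\begin{gather*}
(z)_\la=\prod(z+c),\qquad[\la]=\prod_{c\ne0}c,\\
H(\la)=\prod\big(\la_i-j+\theta(\la'_j-i)+1\big),\qquad H'(\la)=\prod\big(\la_i-j+\theta(\la'_j-i)+\theta\big).
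\end{gather*}
We abbreviate $HH'(\la)=H(\la)H'(\la)$ and $N_*=(N-1)\theta+1$. We use standard facts on the Jack polynomials $P_\la$ with Macdonald's parameter $\alpha=1/\theta$; see \cite[ch.~VI]{Mac} and \cite[ch.~12]{Fo}. In particular,
\begin{equation}\label{binom}
P_\la(1^N)=\frac{(N\theta)_\la}{H'(\la)},\qquad \prod_j(1-u_j)^{-z}=\sum_\la\frac{(z)_\la}{H(\la)}P_\la(u).
\end{equation}

Let $\Sg_N$ be the set of signatures $\nu=(\nu_1\ge\dots\ge\nu_N)\in\Z^N$. The positive and negative entries of $\nu$ form two partitions $\nu^+$ and $\nu^-$. We put $\rk\nu=(\rk\nu^+,\rk\nu^-)$ and compare ranks coordinatewise. The normalized Laurent polynomials $\varphi_\nu=P_\nu/P_\nu(1^N)$ form an orthogonal basis in the space $\HH_N$ of symmetric functions in $L^2(\mu_N)$. Their norms are given by
\begin{equation}\label{dim}
\Dim_N(\nu):=\|\varphi_\nu\|^{-2}=\prod_{i<j}\frac{\mathsf w(\nu_i-\nu_j+\theta(j-i))}{\mathsf w(\theta(j-i))},\qquad \mathsf w(x)=\frac{\Gamma(x+1)\Gamma(x+\theta)}{\Gamma(x)\Gamma(x+1-\theta)}.
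\end{equation}
For a partition $\la$ this equals $(N\theta)_\la(N_*)_\la/HH'(\la)$. By \eqref{binom},
\begin{equation}\label{pair}
\frac{\langle P_\la,\varphi_\la\rangle}{H(\la)}=\frac{P_\la(1^N)}{H(\la)\Dim_N(\la)}=\frac1{(N_*)_\la}.
\end{equation}

On $\varphi_\nu$, the translation $\xi_j\mapsto\xi_j+r$ acts by $e^{ir\ka_N(\nu)}$ and $-L_N$ acts by $E_N(\nu)$, where
\[
\ka_N(\nu)=\frac1N\sum_i\nu_i,\qquad E_N(\nu)=\frac1{N^2}\Big(\sum_i\nu_i^2+\theta\sum_{i<j}(\nu_i-\nu_j)\Big).
\]
Let $\nu_{\rm med}$ be a median entry of $\nu$. Since $\sum_j|\nu_i-\nu_j|\ge\sum_j|\nu_{\rm med}-\nu_j|$ for each $i$,
\begin{equation}\label{med}
\frac1N\sum_i|\nu_i-\nu_{\rm med}|\le\frac2\theta E_N(\nu),\qquad\text{and hence}\qquad \frac1N\sum_i|\nu_i|\le|\ka_N(\nu)|+\frac4\theta E_N(\nu).
\end{equation}

\subsection{Links and their boundary}

The branching rule
\[
\varphi_\la(u_1,\dots,u_N,1^{n-N})=\sum_{\nu\in\Sg_N}\La^n_N(\la,\nu)\varphi_\nu(u_1,\dots,u_N)
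\]
defines stochastic matrices $\La^n_N$ from $\Sg_n$ to $\Sg_N$. The one-step matrix $\La=\La^{N+1}_N$ vanishes unless $\la_i\ge\nu_i\ge\la_{i+1}$ for all $i$. In that case $\nu^\pm\subset\la^\pm$, so that $\rk\nu\le\rk\la$.

For a partition $\la$, let $\om_n(\la)\in\CC$ have the coordinates
\[
a_i=(\la_i-i+\tfrac12)_+/n,\qquad b_i=(\la'_i-i+\tfrac12)_+/n,\qquad d=|\la|/n.
\]
For $\la\in\Sg_n$, put $\om_n(\la)=(\om_n(\la^+),\om_n(\la^-))\in\Om$. We write $\la(n)\to\om$ if $\om_n(\la(n))\to\om$. In that case the measures $\frac1n\sum\delta_{c/n}$, with sums over the boxes of $\la(n)^\pm$, converge weakly to $\rho^\pm$. It follows that $\ka_n(\la(n))\to\ka(\om)$ and $E_n(\la(n))\to E(\om)$. We view measures on $\Sg_n$ as measures on $\Om$ by means of $\om_n$.

\begin{theorem}[Okounkov--Olshanski \cite{OO2}]\label{OO}
The functions $\varphi_{\la(n)}(u_1,\dots,u_N,1^{n-N})$ converge uniformly on $\T^N$ for every $N$ if and only if $\la(n)\to\om$ for some $\om\in\Om$. The limit is $\prod_j\Psi_\om(u_j)$, where
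\[
\Psi_\om(u)=\prod_\pm e^{\gamma^\pm(u^{\pm1}-1)}\prod_i\frac{1+b_i^\pm(u^{\pm1}-1)}{(1-a_i^\pm(u^{\pm1}-1)/\theta)^\theta}.
\]
Every $\om\in\Om$ occurs, and $\Psi_\om$ determines $\om$.
\end{theorem}

Let $\La^\infty_N(\om,\nu)$ be the coefficient of $\varphi_\nu$ in $\prod_{j\le N}\Psi_\om(u_j)$. By the theorem, $\La^n_N(\la(n),\nu)\to\La^\infty_N(\om,\nu)$ whenever $\la(n)\to\om$. Hence $\La^\infty_N(\cdot,\nu)$ is continuous, and the convergence is uniform on compact sets.

\subsection{The rank of a boundary point}

The rank of $(a,b,d)\in\CC$ is the number of neutral boxes $(i,j)$ such that $d>a_1+\dots+a_{i-1}+b_1+\dots+b_{j-1}$. Put $\rk\om=(\rk\om^+,\rk\om^-)$. For $\p\in\Z_{\ge0}^2$, the set $U^\p=\{\om\in\Om:\rk\om\ge\p\}$ is open.

\begin{lemma}\label{rank}
{\rm(i)} If $\la(n)\to\om\in U^\p$, then $\rk\la(n)\ge\p$ for large $n$.

{\rm(ii)} If $\La^\infty_N(\om,\nu)>0$, then $\rk\nu\le\rk\om$.

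{\rm(iii)} Let $\rk\om=\p$, and let $\la^{(n)}$ have the law $\La^\infty_n(\om,\cdot)$. Then $\om_n(\la^{(n)})\to\om$ in probability, and $\rk\la^{(n)}=\p$ with probability tending to $1$.
\end{lemma}

\begin{proof}
A partition avoids the box $(i,j)$ exactly when it lies in the union of the first $i-1$ rows and the first $j-1$ columns. Limits of such partitions satisfy $d=a_1+\dots+a_{i-1}+b_1+\dots+b_{j-1}$. This proves (i). Conversely, a point satisfying this equality is a limit of such partitions. So we can choose $\la(n)\to\om$ with $\rk\la(n)\le\rk\om$, and this proves (ii).

For (iii), realize the $\la^{(n)}$ as a random sequence with backward transitions $\La$. By the reversed martingale theorem, $\La^n_N(\la^{(n)},\cdot)$ converges almost surely to a probability distribution. By Theorem \ref{OO}, $\la^{(n)}$ converges to a random point $\om'$, and $\E\prod_j\Psi_{\om'}(u_j)=\prod_j\Psi_\om(u_j)$. Taking the arguments $(u)$ and $(u,\bar u)$, we see that $\Psi_{\om'}(u)$ has mean $\Psi_\om(u)$ and zero variance. Hence $\om'=\om$. The claim about the rank follows from (i) and (ii).
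\end{proof}

\subsection{The z-measures}\label{sec2.4}

Put
\[
m_z(\la)=\frac{|(z)_\la|^2}{HH'(\la)},\qquad m(\la)=\frac{[\la]^2}{HH'(\la)}.
\]
Let $z\ne0$ and $\Delta=|z|^2/\theta$. The $m_z$-mass of the partitions of size $l$ is $\Delta(\Delta+1)\cdots(\Delta+l-1)/l!$. The normalized weights form a coherent system on the Young graph with Jack multiplicities \cite{BO}. Therefore, under $\om_l$, they converge weakly to a probability measure $Z^z$ on the Thoma simplex \cite{KOO}. Letting $z\to0$ in the normalized weights, we get the coherent system $\theta l\,m(\la)\one_{\{\rk\la=1\}}$. Its limit is, by definition, $Z^0$. Writing points of $\CC$ as $x\sigma$ with $\sigma$ in the simplex, we obtain
\begin{equation}\label{zlim}
n^{-\Delta}\sum_\la m_z(\la)\delta_{\om_n(\la)}\to\frac{x^{\Delta-1}dx}{\Gamma(\Delta)}Z^z(d\sigma),\qquad
\sum_{\rk\la=1}m(\la)\delta_{\om_n(\la)}\to\frac{dx}{\theta x}Z^0(d\sigma).
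\end{equation}
The convergence is vague, on $\CC$ in the first case and on $\CC\setminus\{0\}$ in the second.

\section{The intertwining relation}\label{sec3}

\subsection{Links on the torus}

Let $u_1,\dots,u_{N+1}$ be points of the closed unit disc distinct from $1$. The points $x_j=u_j/(1-u_j)$ lie in the half-plane $\Re x\ge-1/2$. Let $\zeta=(\zeta_1,\dots,\zeta_{N+1})$ have the Dirichlet distribution with all parameters equal to $\theta$. Define $y_1,\dots,y_N$ and $v_1,\dots,v_N$ by
\[
\sum_j\frac{\zeta_j}{T-x_j}=\frac{\prod_k(T-y_k)}{\prod_j(T-x_j)},\qquad y_k=\frac{v_k}{1-v_k}.
\]
The $y_k$ lie in the convex hull of the $x_j$. So $|v_k|\le1$, with equality if $u\in\T^{N+1}$. In the latter case the $x_j$ lie on a line, and $x\mapsto y$ is the Dixon--Anderson kernel. We put
\[
(J_NF)(u)=\E_\zeta F(v).
\]
Setting $T=-1$ gives
\begin{equation}\label{D}
\frac{\prod_j(1-u_j)}{\prod_k(1-v_k)}=1-D,\qquad D:=\sum_j\zeta_ju_j,\qquad |D|\le1 .
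\end{equation}
By continuity from $u=0$, the identity also holds for the principal logarithms of the factors.

The integral representation of Jack polynomials \cite[section 6]{OO1} states that
\begin{equation}\label{int}
\E_\zeta\,\varphi_\mu(y_1,\dots,y_N)=\varphi_\mu(x_1,\dots,x_{N+1})
\end{equation}
for partitions $\mu$ with at most $N$ rows. Both sides are polynomials in $x$, so this holds for complex $x$ too.

\subsection{The main identity}

For $\nu\in\Sg_N$ put
\[
g_N(\nu;z,w)=(-1)^{\sum\nu_i}\prod_{i=1}^N\frac{\Gamma(z+w+\theta(i-1)+1)\,\Gamma(\theta(i-1)+1)}{\Gamma(z-\nu_i+\theta(i-1)+1)\,\Gamma(w+\nu_i+\theta(N-i)+1)}.
\]
In terms of boxes,
\begin{equation}\label{gbox}
g_N(\nu;z,w)=g_N(0;z,w)\,\frac{(-z)_{\nu^+}}{(w+N_*)_{\nu^+}}\,\frac{(-w)_{\nu^-}}{(z+N_*)_{\nu^-}},\qquad g_N(0;z,0)=1 .
\end{equation}
If $\la\in\Sg_{N+1}$ interlaces with $\nu$, then $g_{N+1}(\la)/g_N(\nu)$ is a polynomial in $(z,w)$ times
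\begin{equation}\label{ratio}
\frac{\Gamma(z+w+N\theta+1)}{\Gamma(z-\la_{N+1}+N\theta+1)\,\Gamma(w+\la_1+N\theta+1)}.
\end{equation}

\begin{proposition}\label{main}
Let $N\ge0$, $\la\in\Sg_{N+1}$ and $\nu\in\Sg_N$. Let $u$ have the law $\mu_{N+1}$. For real $z$ and $\Re(z+w)\ge0$,
\begin{equation}\label{key}
\E\Big[(1-D)^z(1-\bar D)^w\,\varphi_\nu(v)\,\overline{\varphi_\la(u)}\Big]=\frac{\La(\la,\nu)}{\Dim_N(\nu)}\,\frac{g_{N+1}(\la;z,w)}{g_N(\nu;z,w)}.
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step} 1. Consider the series over partitions
\[
K^{N}(u,\tau)=\sum_\mu\frac{(-z)_\mu}{H(\mu)}P_\mu(u)\varphi_\mu(\tau),
\]
a formal power series in $u_1,\dots,u_N$ whose coefficients are polynomials in $\tau_1,\dots,\tau_N$. In terms of the Jack binomial coefficients, one has \cite[section 2]{BF}
\[
\sum_j\partial_j\varphi_\la=\sum_\mu\binom\la\mu\varphi_\mu,\qquad
\sum_j(u_j^2\partial_j-zu_j)\frac{P_\mu}{H(\mu)}=\sum_\la(c-z)\binom\la\mu\frac{P_\la}{H(\la)},
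\]
where $\la/\mu$ is a single box of content $c$. Thus the first operator, acting in $\tau$, and the second operator, acting in $u$, agree on $K^N$. Exponentiating, we get the known transformation formula
\begin{equation}\label{cov}
\prod_j(1-u_j)^{-z}\,K^N(u,1+\tau)=K^N\Big(\frac u{1-u},\tau\Big).
\end{equation}

\emph{Step} 2. Since $P_\mu(y)\varphi_\mu(\tau)=\varphi_\mu(y)P_\mu(\tau)$, formula \eqref{int} and the stability of Jack polynomials give $\E_\zeta K^N(y,\tau)=K^{N+1}(x,(\tau,0))$. Apply \eqref{cov} to both sides, use \eqref{D}, and rename $1+\tau$ as $\tau$. The result is
\[
\E_\zeta\big[(1-D)^zK^N(v,\tau)\big]=K^{N+1}(u,(\tau,1)).
\]
Comparing the coefficients of $\varphi_\nu(\tau)$, we obtain for every partition $\nu$
\[
\E_\zeta\big[(1-D)^zP_\nu(v)\big]=\sum_\la\La(\la,\nu)\,\frac{(-z)_\la H(\nu)}{(-z)_\nu H(\la)}\,P_\la(u).
\]
The sum is over partitions. The ratio $(-z)_\la/(-z)_\nu$ is a polynomial, so the identity holds for all $z$.

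For $z\ge0$ the left side is a bounded holomorphic function in the open polydisc. It is continuous at the points of $\T^{N+1}$ with all $u_j\ne1$. So its Taylor series is also its expansion in $\HH_{N+1}$. By \eqref{pair} and \eqref{gbox}, this proves \eqref{key} when $w=0$, $z\ge0$, and $\la,\nu$ are partitions.

\emph{Step} 3. On the torus, \eqref{D} gives $(1-\bar D)/(1-D)=-\prod v_k/\prod u_j$. Hence replacing $(z,w)$ by $(z-1,w+1)$ in the left side of \eqref{key} has the same effect as adding $1$ to all entries of $\la$ and $\nu$ and changing the sign. The right side behaves in the same way. So, for any fixed $z$, $\la$ and $\nu$, formula \eqref{key} holds for all large integers $w$.

Both sides are holomorphic in the half-plane $\Re(z+w)>0$ and continuous in its closure. Since $\Re(1-D)\ge0$, the left side is $O(2^{\Re w}e^{\pi|\Im w|/2})$. By \eqref{ratio}, the right side grows polynomially. Carlson's theorem completes the proof.
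\end{proof}

The case $z=w=0$, $\la=0$ shows that $v$ has the law $\mu_N$. So $J_N$ is a contraction from $\HH_N$ to $\HH_{N+1}$. We put $J^n_N=J_{n-1}\cdots J_N$.

\subsection{The degeneration $z,w\to0$}

Define
\[
h_N(\nu)=\frac{[\nu^+]}{(N_*)_{\nu^+}}\,\frac{[\nu^-]}{(N_*)_{\nu^-}},\qquad M_N(\nu)=h_N(\nu)^2\Dim_N(\nu).
\]
The numbers $h_N(\nu)$ are nonzero. Therefore
\[
(\F_NF)(\nu)=\frac{\langle F,\varphi_\nu\rangle}{h_N(\nu)}
\]
defines a unitary operator $\F_N:\HH_N\to L^2(\Sg_N,M_N)$. Let $M_N^\p$ be the restriction of $M_N$ to the signatures of rank $\p$. Let $G_\nu=\varphi_\nu h_N(\nu)\Dim_N(\nu)$, so that $\F_NG_\nu$ is the indicator of $\nu$.

\begin{proposition}\label{inter}
Let $\nu\in\Sg_N$ have rank $\p$, and let $n>N$. Then
\begin{gather}
(\F_nJ^n_NG_\nu)(\la)=\La^n_N(\la,\nu)\,\one_{\{\rk\la=\p\}},\label{intertw}\\
\sum_\la M_n^\p(\la)\La^n_N(\la,\nu)\le M_N(\nu).\label{sub}
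\end{gather}
\end{proposition}

\begin{proof}
The rank is monotone along interlacing sequences, so it suffices to take $n=N+1$. Put $z=\eps$ and $w=-\eps$. By \eqref{gbox},
\begin{equation}\label{deg}
g_N(\nu)=(-\eps)^{p^+}\eps^{p^-}\big(h_N(\nu)+o(1)\big),\qquad\eps\to0 .
\end{equation}
So $g_{N+1}(\la)/g_N(\nu)$ tends to $h_{N+1}(\la)/h_N(\nu)$ if $\rk\la=\p$, and to $0$ if $\rk\la$ is larger. Now \eqref{intertw} is the case $z=w=0$ of \eqref{key}.

For \eqref{sub}, take a small $\eps\notin\Z+\theta\Z$, so that no $g_N(\nu)$ vanishes. The function $f_N=\prod_j(1-u_j)^\eps(1-\bar u_j)^{-\eps}$ has modulus one. By \eqref{D}, the left side of \eqref{key} is $\langle Q\varphi_\nu,\varphi_\la\rangle$, where $QF=f_{N+1}J_N(F/f_N)$.

Since $Qf_N=f_{N+1}$ and $\La$ is stochastic, induction on $N$ gives $\langle f_N,\varphi_\nu\rangle=g_N(\nu)$. Since $J_N$ preserves integrals, $\langle Q\varphi_\nu,f_{N+1}\rangle=\langle\varphi_\nu,f_N\rangle$. By Parseval's identity, this reads
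\[
\sum_\la g_{N+1}(\la)^2\Dim_{N+1}(\la)\,\La(\la,\nu)=g_N(\nu)^2\Dim_N(\nu).
\]
Divide by $\eps^{2(p^++p^-)}$, and apply \eqref{deg} and Fatou's lemma.
\end{proof}

The weights $g_N^2\Dim_N$ are a case of the zw-measures with Jack parameter \cite{O03b}.

\section{The limit Fourier transform}\label{sec4}

\subsection{The boundary of the chain of tori}

Let $u^{(1)},u^{(2)},\dots$ be the random sequence in which $u^{(N)}$ has the law $\mu_N$ and the backward transitions are the kernels $J_N$. Let $\Xi^N$ be the rescaled configuration of $u^{(N)}$. We use two known results.

\smallskip
(a) Consider any sequence of random real configurations $\mathsf x^{(N)}$, with $N$ points, linked by the Dixon--Anderson kernels. Then the following quantities converge almost surely: the positive part of the $i$th largest entry of $\mathsf x^{(N)}/N$, the negative part of its $i$th smallest entry, the sum of its entries, and the sum of their squares. The limits generate the tail $\sigma$-algebra up to null sets (Assiotis and Najnudel \cite{AN1}).

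\smallskip
(b) Under $\mu_N$, the number of points in an arc $I$ has variance at most $C\log(2+N|I|)$ (Najnudel and Vir\'ag \cite{NV}).

\begin{lemma}\label{tail}
Almost surely, $\Xi^N$ converges vaguely to a configuration $\Xi$ with the law $\Sine_\beta$. For $F\in\HH_N$,
\[
(J^n_NF)(u^{(n)})\to J^\infty_NF:=\E[F(u^{(N)})\mid\Xi]\quad\text{in }L^2.
\]
The ranges of the operators $J^\infty_N$ span a dense subspace of $\HH:=L^2(\Sine_\beta)$.
\end{lemma}

\begin{proof}
Apply (a) to the points $\mathsf x_j=\cot(\xi_j/2N)$. This gives the vague convergence, and the nonzero limits of the extreme entries of $\mathsf x^{(N)}/N$ are the numbers $2/\xi$, $\xi\in\Xi$.

We claim that the limits of the two sums are functions of $\Xi$. It suffices to show that the entries with $|\mathsf x_j|\le\eps N$ contribute little, uniformly in $N$. The points $\mathsf x_j$ have intensity $N/\pi(1+x^2)$, so the expected contribution to the sum of squares is at most $2\eps/\pi$. The contribution to the plain sum is
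\[
\int_0^\eps\big(\#\{j:s<\mathsf x_j/N\le\eps\}-\#\{j:s<-\mathsf x_j/N\le\eps\}\big)\,ds .
\]
The two counts have equal means. By (b), the $L^2$ norm of the integral is at most $C\int_0^\eps\log^{1/2}(2+1/s)\,ds$. This proves the claim.

So $\Xi$ generates the tail $\sigma$-algebra, and the second assertion is the reversed martingale theorem. Finally, if $G$ is a bounded continuous function of a configuration, then $\E[G(\Xi^N)\mid\Xi]\to G(\Xi)$ in $L^2$. This gives the density.
\end{proof}

We say that $F_n\in\HH_n$ \emph{converge strongly} to $F\in\HH$ if $F_n(u^{(n)})\to F(\Xi)$ in $L^2$.

\begin{lemma}\label{tight}
If $F_n$ converge strongly, then the measures $|\F_nF_n|^2M_n$ are tight on $\Om$.
\end{lemma}

\begin{proof}
The operators $\F_n$ are unitary, so it suffices to treat one approximating sequence for each limit in a dense subset of $\HH$. Take $F_n=\Phi(\Xi^n(\psi_1),\dots,\Xi^n(\psi_k))$, where $\psi_i\in C_c^\infty(\R)$ and $\Phi$ is smooth and bounded, with bounded gradient. By (b), the integrals of $\sum_j|\partial F_n/\partial\xi_j|^2$ and of $|\sum_j\partial F_n/\partial\xi_j|^2$ against $\mu_n$ are bounded. They are equal to the integrals of $E_n$ and of $\ka_n^2$ against $|\F_nF_n|^2M_n$. Now use \eqref{med}.
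\end{proof}

\subsection{The limit measure}

\begin{proposition}\label{limM}
The measures $M^\p_n$ converge vaguely on $U^\p$ to a Radon measure $M^\p$ concentrated on $\{\rk\om=\p\}$. For $\nu\in\Sg_N$ of rank $\p$,
\begin{equation}\label{subinf}
\int\La^\infty_N(\om,\nu)\,M^\p(d\om)\le M_N(\nu).
\end{equation}
The functions $\La^\infty_N(\cdot,\nu)$ with $\rk\nu=\p$ and $N\ge1$ span a dense subspace of $L^2(M^\p)$.
\end{proposition}

\begin{proof}
Let $\om\in U^\p$. If $\rk\om\ne\p$, then by Lemma \ref{rank}(i) some neighbourhood of $\om$ has zero $M_n^\p$-mass for large $n$. If $\rk\om=\p$, then by Lemma \ref{rank}(iii) there is $\nu$ of rank $\p$ with $\La^\infty_N(\om,\nu)>0$. By \eqref{sub}, some neighbourhood of $\om$ then has bounded mass. So vague limit points exist. Each of them is concentrated on $\{\rk\om=\p\}$ and satisfies \eqref{subinf}.

Let $M^\p$ be a limit point and let $\phi\in C_c(U^\p)$. Consider the finite sums
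\[
\phi^{(n)}(\om)=\sum_{\la\in\Sg_n,\ \rk\la=\p}\La^\infty_n(\om,\la)\,\phi(\om_n(\la)).
\]
By Lemma \ref{rank}(iii), $\phi^{(n)}\to\phi$ pointwise on $\{\rk\om=\p\}$. By Jensen's inequality and \eqref{subinf},
\[
\int|\phi^{(n)}|^2dM^\p\le\int|\phi|^2dM_n^\p .
\]
Fatou's lemma shows that $\int|\phi|^2dM^\p\le\int|\phi|^2dM'$ for every other limit point $M'$. By symmetry, the limit point is unique. The same inequality now gives $\limsup\|\phi^{(n)}\|\le\|\phi\|$ in $L^2(M^\p)$. Together with the pointwise convergence, this implies $\phi^{(n)}\to\phi$ in $L^2(M^\p)$.
\end{proof}

We put $M=\sum_\p M^\p$. The summands live on disjoint sets.

\subsection{The Plancherel theorem}

\begin{theorem}\label{thm4}
{\rm(i)} There is a unique unitary operator $\F:\HH\to L^2(\Om,M)$ such that, for all $N$ and all $\nu\in\Sg_N$,
\[
(\F J^\infty_NG_\nu)(\om)=\La^\infty_N(\om,\nu)\,\one_{\{\rk\om=\rk\nu\}}.
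\]

{\rm(ii)} Let $\phi_n$ be uniformly bounded functions on $\Sg_n$, and let $\phi$ be a continuous function on $\Om$ such that $\phi_n(\la(n))\to\phi(\om)$ whenever $\la(n)\to\om$. If $F_n$ converge strongly to $F$, then $\F_n^{-1}\phi_n\F_nF_n$ converge strongly to $\F^{-1}\phi\F F$.
\end{theorem}

\begin{proof}
\emph{Step} 1. Let $\nu\in\Sg_N$ and $\nu'\in\Sg_{N'}$ have the same rank $\p$. We claim that
\begin{equation}\label{gram}
\sum_\la M_n^\p(\la)\,\phi_n(\la)\,\La^n_N(\la,\nu)\La^n_{N'}(\la,\nu')\to\int\phi(\om)\,\La^\infty_N(\om,\nu)\La^\infty_{N'}(\om,\nu')\,M^\p(d\om).
\end{equation}
By \eqref{intertw}, Lemmas \ref{tail} and \ref{tight}, and the Cauchy--Schwarz inequality, the sum outside a large compact set $\mathcal K\subset\Om$ is uniformly small. By \eqref{sub}, the part of $\mathcal K$ where $\La^\infty_{N'}(\cdot,\nu')<\eps$ contributes $O(\eps)+o(1)$. The same holds for the integral, by \eqref{subinf}. The rest of $\mathcal K$ is compact, and it lies in $U^\p$ by Lemma \ref{rank}(ii). There the vague convergence applies. This proves \eqref{gram}.

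\emph{Step} 2. Take $\phi=1$. The left side of \eqref{gram} is $\langle J^n_NG_\nu,J^n_{N'}G_{\nu'}\rangle$, which tends to $\langle J^\infty_NG_\nu,J^\infty_{N'}G_{\nu'}\rangle$. For different ranks these scalar products vanish, by \eqref{intertw}. So $\F$ is an isometry on the span of the vectors $J^\infty_NG_\nu$. This span is dense by Lemma \ref{tail}, and its image is dense by Proposition \ref{limM}. This proves (i).

\emph{Step} 3. In (ii) the operators are uniformly bounded, so we may assume that $F_n=J^n_NG_\nu$. Denote the resulting vectors by $F_n'$ and $F'$. Let $G$ be a finite linear combination of the vectors $J^\infty_{N'}G_{\nu'}$, and let $G_n$ be the same combination of the vectors $J^n_{N'}G_{\nu'}$. By \eqref{gram}, applied to $\phi$ and to $|\phi|^2$, we have $\|F'_n-G_n\|\to\|F'-G\|$. The $G_n$ converge strongly to $G$, and $G$ can be taken arbitrarily close to $F'$. Hence $F'_n$ converge strongly to $F'$.
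\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
Take $\phi_n=e^{-tE_n}$. The semigroups $e^{tL_n}$ converge strongly to $T(t)=\F^{-1}e^{-tE}\F$. So $T(t)$ is self-adjoint and preserves positivity and constants. It therefore defines a reversible Markov process. Multiplication by $G(\Xi^n)$, with $G$ bounded and continuous, also preserves strong convergence. Alternating these two operations, we get the convergence of the finite-dimensional distributions.

Next take $\phi_n=e^{ir\ka_n}$ and apply (ii) to the functions used in Lemma \ref{tight}. This shows that $\F^{-1}e^{ir\ka}\F$ is the translation by $r$.
\end{proof}

\section{The Plancherel measure}\label{sec5}

\subsection{Factorization}

Let $\nu\in\Sg_n$ have the parts $\nu^+=\la$ and $\nu^-=\mu$. In \eqref{dim}, the factor that couples a row of $\la$ with a row of $\mu$ can be written as a telescoping product over pairs of boxes. This gives $\Dim_n(\nu)=\Dim_n(\la)\Dim_n(\mu)\X_n$, where
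\[
\X_n=\prod\frac{(y^2-1)(y^2-\theta^2)}{y^2(y^2-(1-\theta)^2)},\qquad y=n_*+c+c'\ge1+\theta,
\]
and $c,c'$ run over the contents of $\la$ and $\mu$. Each factor lies in $(0,1)$ and equals $1-2\theta/y^2+O(y^{-4})$. Consequently,
\begin{equation}\label{fact}
M_n(\nu)=m(\la)W_n(\la)\cdot m(\mu)W_n(\mu)\cdot\X_n,\qquad W_n(\la)=\frac{(n\theta)_\la}{(n_*)_\la}.
\end{equation}
Suppose that $\nu(n)\to\om$ with $b_1^++b_1^-<1$. By the convergence of the contents, $\X_n\to\X(\om)$ and
\[
W_n(\nu^\pm)\to\exp\Big((\theta-1)\int\frac{\rho^\pm(ds)}{\theta+s}\Big)=W(\om^\pm).
\]
So Theorem \ref{thmB} follows from the next two lemmas.

\begin{lemma}\label{chiral}
The measures $\sum_{\rk\la=p}m(\la)\delta_{\om_n(\la)}$ converge to $m^p$ vaguely on the set of points of $\CC$ of rank at least $p$.
\end{lemma}

\begin{proof}
The case $p=0$ is trivial, and for irrational $\theta$ the case $p=1$ is \eqref{zlim}. Let $\theta$ be rational and $p\ge1$. We obtain the density \eqref{dens}; for $p=1$ it must then agree with \eqref{zlim}.

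A partition $\la$ of rank $p$ lies in the union of the first $A$ rows and the first $B=\theta A$ columns. Suppose first that it contains the rectangle $B^A$. Let $\alpha$ be the part of $\la$ to the right of the rectangle, and let $\tilde\alpha$ be the transpose of the part below it. The contributions to $m(\la)$ are as follows.
\begin{itemize}
\item The rectangle gives $[B^A]^2\prod_{i,j}(\alpha_i+\theta\tilde\alpha_j+O(1))^{-2}$, where all factors are positive.
\item The part $\alpha$ gives $(A\theta)_\alpha^2/HH'(\alpha)=\Dim_A(\alpha)\,(A\theta)_\alpha/(A_*)_\alpha$.
\item The part $\tilde\alpha$ gives the same expression with $(A,\theta)$ replaced by $(B,1/\theta)$.
\end{itemize}
Put $\hat a_i=\alpha_i+A+1-i$ and $\hat b_j=\tilde\alpha_j+B+1-j$. By \eqref{dim} and Stirling's formula, the ratio $m(\la)/\varrho(\hat a,\hat b)$ is bounded above and below. It tends to $1$ when all coordinates and their gaps tend to infinity, provided that
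\begin{equation}\label{Cp}
C_p=[B^A]^2\prod_{i=1}^A\frac{\Gamma(\theta)}{\Gamma(i\theta)^2}\prod_{j=1}^B\frac{\Gamma(1/\theta)}{\Gamma(j/\theta)^2}.
\end{equation}
If $\la$ does not contain the rectangle, we replace it by $\la\cup B^A$. This changes boundedly many contents and hooks, so it changes $m(\la)$ by a bounded factor. The replacement is boundedly many-to-one.

The function $\varrho$ is homogeneous of degree $-A-B$. On the cube of side $1/2$ centred at $(\hat a,\hat b)$ it varies by a bounded factor. So our measures are Riemann sums for $\varrho$, dominated by a constant times its integral. It remains to check that $\varrho$ is locally integrable on the set of points of rank at least $p$. Where $d<1/2$, the factor $W_n$ is bounded below, so this follows from Proposition \ref{limM} and Fatou's lemma. By homogeneity it holds everywhere.
\end{proof}

\subsection{The wall}

We need the weights near the signature $k^n=(k,\dots,k)$, $k\ge1$. Let $\nu=k^n+\bar\nu$ be a partition. Put $\bar\nu^+=\la$ and $\bar\nu^-=\mu$, and assume that $\mu$ has at most $n/2$ rows. Then $\nu$ is obtained from the rectangle $k^n$ by adding $\la$ and removing a rotated copy of $\mu$. Also $\Dim_n(\nu)=\Dim_n(\bar\nu)$. Hence, for large $n$,
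\begin{equation}\label{shift}
M_n(\nu)=M_n(k^n)\,\frac{\prod_{c\ne-k}(k+c)^2}{HH'(\la)}\,m_{-k}(\mu)\,\Theta_n,\qquad
\Theta_n=\X_n\,\frac{(n\theta)_\la(n_*)_\la}{(n_*+k)_\la^2}\,\frac{(n\theta)_\mu(n_*)_\mu}{(n_*-k)_\mu^2},
\end{equation}
where $c$ runs over the contents of $\la$. Further, $M_n(k^n)=h_n(k^n)^2$, and the $j$th column of $k^n$ contributes a factor of order $\Gamma(n-(j-1)/\theta)/\Gamma(n+j/\theta)$ to $h_n$. Keeping track of the constants, we find
\begin{equation}\label{amp}
M_n(k^n)\asymp n^{-2k^2/\theta},\qquad n^{2k^2/\theta}M_n^{(1,0)}(k^n)\to\mathsf A_k .
\end{equation}
Note that $\mathsf A_k=0$ exactly when $k^n$ contains a second neutral box for large $n$.

\begin{lemma}\label{wall}
The set $\{b_1^++b_1^-=1\}$ has $M$-measure zero.
\end{lemma}

\begin{proof}
First let $\p=(p,0)$. It suffices to consider the set $S$ of points of rank $\p$ with $b_1^+=\dots=b_k^+=1$, $b^+_{k+1}<1-\eps$ and $d^+<C$, where $k\ge1$. For $\om\in S$, the function $u^{-k}\Psi_\om(u)$ is again of the form $\Psi_{\om'}$, with $(\om')^-=0$. By Lemma \ref{rank}, the measure $\La^\infty_n(\om,\cdot)$ concentrates, as $n\to\infty$, on signatures $k^n+\la$ of rank $\p$ in which $\la$ is a partition with at most $(1-\eps)n$ rows and at most $Cn$ boxes. By \eqref{subinf} and Fatou's lemma, $M^\p(S)$ is at most the lower limit of the $M_n$-mass of these signatures.

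For such signatures $\Theta_n$ is bounded, and the middle factor in \eqref{shift} is at most $4^pm_z(\la)$ with $z=k+i/2$. By section \ref{sec2.4} and \eqref{amp}, their mass is $O(n^{-2k^2/\theta}n^{(k^2+1/4)/\theta})$, which tends to zero. So $M^{(p,0)}$ does not charge the wall, and therefore it has the form stated in Theorem \ref{thmB}. The same holds for $M^{(0,p)}$.

In general, \eqref{fact} and $\X_n\le1$ give $M^{(p^+,p^-)}\le M^{(p^+,0)}\otimes M^{(0,p^-)}$. The product is absolutely continuous with respect to $m^{p^+}\otimes m^{p^-}$ and lives on $\{b_1^+<1,\ b_1^-<1\}$. The measure $m^{p^+}$ is invariant under dilations, so it does not charge a set $\{b_1=s\}$ with $s>0$. Fubini's theorem completes the proof.
\end{proof}

This proves Theorem \ref{thmB}.

\section{Density correlations}\label{sec6}

In this section $M$ stands for $M^{(1,0)}$, so that $\om^-=0$ and $\ka=d^+$. We drop the superscript $+$.

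\subsection{The exact formula}

Differentiating the second formula in \eqref{binom} at $z=0$ gives
\[
\sum_ju_j^k=k\sum_{|\la|=k,\ \rk\la=1}\frac{[\la]}{H(\la)}P_\la(u),\qquad k\ge1 .
\]
By \eqref{pair}, the transform $\F_n$ of this function equals $k$ on the partitions of size $k$ and rank $1$, and vanishes elsewhere. For large $n$,
\[
\Xi^n(\psi)=\frac1{2\pi n}\sum_{k\in\Z}\hat\psi(k/n)\sum_ju_j^k .
\]
So the transform of the centred function $\Xi^n(\psi)$ is $\frac1{2\pi}|\ka_n|\hat\psi(\ka_n)$ on the ranks $(1,0)$ and $(0,1)$, and is zero on the other ranks.

The functions $\Xi^n(\psi)$ are bounded in $L^2$ by (b) and converge almost surely, so they converge weakly to $\Xi(\psi)$. Pair them with $J^n_NG_\nu$. The function $|\ka|\hat\psi(\ka)$ vanishes at $0$ and at infinity, so \eqref{sub} and Proposition \ref{limM} allow us to pass to the limit. By Fatou's lemma, this function is square integrable. We conclude that the transform $\F$ of the centred function $\Xi(\psi)$ is $\frac1{2\pi}|\ka|\hat\psi(\ka)$ on these two ranks, and is zero on the others. By the symmetry between the two ranks,
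\begin{equation}\label{C}
C(r,t)=\frac1{2\pi^2}\Re\int\ka^2|\hat\psi(\ka)|^2e^{ir\ka-tE}\,dM .
\end{equation}
With Theorem \ref{thmB}, this proves Theorem \ref{thmC}(i).

Apply the same transform to $e^{ik\xi}\psi_0(\xi)$, where $\hat\psi_0$ has no zeros in $[-1,1]$. The norms of the corresponding linear statistics are bounded in $k$. Hence
\begin{equation}\label{trb}
\sup_{k\ge2}M(|\ka-k|\le1)<\infty .
\end{equation}

\subsection{A vector field that preserves $M$}

For a polynomial $\phi$, put $I_\phi=\int\phi\,d\rho$. In particular, $\ka=I_1$ and $E=I_{\theta+2s}$. Define
\begin{equation}\label{V}
VI_\phi=I_{(s(s+\theta)\phi)'}=\theta\gamma\,\phi(0)+\sum_ia_i(a_i+\theta)\phi(a_i)+\theta\sum_ib_i(1-b_i)\phi(-\theta b_i),
\end{equation}
and extend $V$ to smooth functions of finitely many $I_\phi$ by the chain rule. From \eqref{V} we get
\begin{equation}\label{VE}
V\ka=E,\qquad |V^jE|\le C_j(1+\ka)^{j}E\quad(j\ge0).
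\end{equation}

\begin{lemma}\label{ward}
Let $G=\Phi(I_1,I_{\phi_2},\dots,I_{\phi_l})$, where $\Phi$ is smooth and vanishes unless its first argument lies in a fixed compact subset of $(0,\infty)$. Then $\int VG\,dM=0$.
\end{lemma}

\begin{proof}
We use Kerov's transition and cotransition measures \cite{Ke}. These are nonnegative weights $\pi^\uparrow_\la$ on the addable boxes of $\la$ and $\pi^\downarrow_\la$ on its removable boxes. Write $c$ for the content of a box, and put $y=c+1-\theta$. The weights are defined by
\begin{gather*}
\mathcal R(x):=x\prod_{\square\in\la}\Big(1-\frac\theta{(x-c)(x-y)}\Big)=x-\theta\sum\frac{\pi^\downarrow_\la(\square)}{x-y},\qquad
\frac1{\mathcal R(x)}=\sum\frac{\pi^\uparrow_\la(\square)}{x-c}.
\end{gather*}
They satisfy
\[
\frac{\pi^\uparrow_\la(\square)}{HH'(\la)}=\theta\,\frac{\pi^\downarrow_{\la+\square}(\square)}{HH'(\la+\square)}.
\]
Put
\[
\mathrm{up}(\la,\square)=c^2(n\theta+c)\,\pi^\uparrow_\la(\square),\qquad \mathrm{down}(\la,\square)=\theta(n\theta+y)\,\pi^\downarrow_\la(\square).
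\]
By \eqref{fact}, for nonempty $\la$ we have
\[
M^{(1,0)}_n(\la)\,\mathrm{up}(\la,\square)=M^{(1,0)}_n(\la+\square)\,\mathrm{down}(\la+\square,\square).
\]
Here both sides vanish if the new box is neutral or lies in row $n+1$. Expanding $1/\mathcal R$ at infinity, we find $\sum\pi^\downarrow=|\la|$, $\sum c^2\pi^\uparrow=\theta\sum\pi^\downarrow$ and $\sum c^3\pi^\uparrow=\theta\sum y\pi^\downarrow$. So the total up and down rates at $\la$ are equal. Therefore every finitely supported function $G_n$ with $G_n(\varnothing)=0$ satisfies
\begin{equation}\label{disc}
\sum_\la M^{(1,0)}_n(\la)\sum_\square(\theta+y/n)\,\pi^\downarrow_\la(\square)\,\big(G_n(\la)-G_n(\la-\square)\big)=0 .
\end{equation}

Let $G_n$ be obtained from $G$ by replacing each $I_\phi$ with $\frac1n\sum_{\square\in\la}\phi(c/n)$. Then
\[
G_n(\la)-G_n(\la-\square)=\frac1n\sum_i\partial_i\Phi\cdot\phi_i(y/n)+O(n^{-2}),\qquad\phi_1=1.
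\]
If $\la(n)\to\om$ and $|x|$ is large, the two expressions for $\mathcal R(nx)$ give
\[
\frac1n\sum\frac{\pi^\downarrow_\la(\square)}{x-y/n}\to x\int\frac{\rho(ds)}{(x-s)^2}.
\]
By Cauchy's formula, $\frac1n\sum\pi^\downarrow_\la(\square)f(y/n)\to I_{(sf)'}$ for every polynomial $f$. Take $f=(\theta+s)\phi_i$. We see that the inner sum in \eqref{disc} tends to $VG(\om)$. Proposition \ref{limM} completes the proof.
\end{proof}

\subsection{The measure near the points of zero energy}\label{sec6.3}

The energy vanishes only when $a=0$, $\gamma=0$, and all $b_i$ are $0$ or $1$. Put $\delta=\theta/8$. If $E<\delta$, then $\ka$ is within $1/4$ of an integer $k\ge0$, by \eqref{med}. Let $\mathcal N_k$ be the corresponding part of $\{E<\delta\}$.

\begin{lemma}\label{local}
Let $k\ge1$ and $\Delta=k^2/\theta$. The law of $(\ka,E)$ under the restriction of $M$ to $\mathcal N_k$ coincides with the law of $(k+x-y,\ E(x\sigma,y\sigma'))$ under the measure
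\[
\frac{\mathsf A_k}{\Gamma(\Delta)^2}\,\Theta(x\sigma,y\sigma')\,(xy)^{\Delta-1}dx\,dy\,Z^k(d\sigma)\,Z^{-k}(d\sigma'),
\]
restricted to $x+y\le1/4$ and $E(x\sigma,y\sigma')<\delta$. Here $\Theta$ is smooth in $(x,y)$ for $x+y\le1/2$, with derivatives bounded uniformly in $\sigma,\sigma'$. It satisfies $\Theta(0,0)=1$ and $\Theta\le e^{Ck}$.
\end{lemma}

\begin{proof}
Let $E_n(\nu)<\delta$ and $|\ka_n(\nu)-k|<1/2$. By \eqref{med}, $\nu=k^n+\bar\nu$ with $\sum|\bar\nu_i|<n/4$. Put $\bar\nu^+=\la$ and $\bar\nu^-=\mu$. For large $n$, formula \eqref{shift} gives
\[
M_n^{(1,0)}(\nu)=M_n^{(1,0)}(k^n)\,m_k(\la)\,m_{-k}(\mu)\,\Theta_n .
\]
Indeed, if $\nu$ has a negative entry or a second neutral box, then one of the first three factors vanishes. As $\bar\nu\to(x\sigma,y\sigma')$, we have $\ka_n(\nu)\to k+x-y$ and $E_n(\nu)\to E(x\sigma,y\sigma')$. Also
\[
\Theta_n\to\Theta=\X\cdot\exp\Big((\theta-1-2k)\int\frac{\rho_{x\sigma}(ds)}{\theta+s}+(\theta-1+2k)\int\frac{\rho_{y\sigma'}(ds)}{\theta+s}\Big).
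\]
The measure $\rho_{x\sigma}$ is $x$ times the dilation of $\rho_\sigma$ by $x$, so $\Theta$ has the stated properties. It remains to apply \eqref{zlim}, \eqref{amp} and Proposition \ref{limM}.
\end{proof}

For $x+y\le1/2$ we have
\begin{equation}\label{Eloc}
E(x\sigma,y\sigma')=\theta(x+y)+x^2e(\sigma)+y^2e(\sigma')\ge\theta(x+y)/2,
\end{equation}
where $e(\sigma)=\sum a_i^2-\theta\sum b_i^2\in[-\theta,1]$. Since $\mathsf A_k\le k^{Ck^2}$ for $k\ge2$, the lemma gives
\[
M(\mathcal N_k\cap\{E\le\eps\})\le k^{Ck^2}\eps^{2k^2/\theta}.
\]
This is at most $\eps^{k^2/\theta}$ when $\eps\le k^{-C_1}$, with $C_1$ independent of $k$. Together with \eqref{trb}, it follows that
\begin{equation}\label{neg}
\int_{\mathcal N_k}E^{-L}\,dM\le Ck^{C_1L}\qquad\text{if }k\ge2\text{ and }k^2/\theta>L+1 .
\end{equation}

\subsection{Proof of Theorem \ref{thmC}(ii)}

Choose $\chi\in C_c^\infty(-\delta,\delta)$ equal to $1$ near $0$, and define
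\[
c_k(r,t)=\int_{\mathcal N_k}\chi(E)\,\ka^2|\hat\psi(\ka)|^2e^{ir(\ka-k)-tE}\,dM .
\]

\emph{Step} 1: the remainder. Given an integer $L$, choose $K\ge2$ with $K^2/\theta>L+1$. Subtract $\sum_{k\le K}e^{ikr}c_k$ from the integral in \eqref{C}. What is left is $\int\eta\,e^{ir\ka-tE}dM$, where $\eta$ is a smooth function of $(\ka,E)$. It vanishes near the points of zero energy with $\ka\le K$. By \eqref{VE}, each $V^j\eta$ decreases faster than any power of $\ka$. By \eqref{trb} and \eqref{neg}, a large negative power of $1+\ka$ times $E^{-L}$ is integrable over the support of $\eta$.

If $t\ge|r|$, the bound $e^{-tE}\le C(tE)^{-L}$ shows that the remainder is $O(R^{-L})$.

If $|r|\ge t$, we integrate by parts. Since $Ve^{ir\ka}=irEe^{ir\ka}$, Lemma \ref{ward} gives
\[
\int e^{ir\ka}G\,dM=\frac ir\int e^{ir\ka}\,V(G/E)\,dM .
\]
We apply this $L$ times, starting from $G=\eta e^{-tE}(1-\chi(E/\eps))\chi(\eps\ka)$. By \eqref{VE}, the $V$-derivatives of the last three factors are bounded by powers of $1+\ka$, uniformly in $t\ge0$ and $0<\eps\le1$. Each step costs a factor $(rE)^{-1}$ and a power of $1+\ka$. Letting $\eps\to0$, we again get $O(R^{-L})$.

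\emph{Step} 2: the harmonics. Let $k\ge1$. By Lemma \ref{local}, $c_k$ is $\mathsf A_k\Gamma(\Delta)^{-2}$ times the average over $(\sigma,\sigma')$ of
\[
\int_0^\infty\!\!\int_0^\infty(xy)^{\Delta-1}e^{ir(x-y)}e^{-tE(x\sigma,y\sigma')}\,Y(x,y)\,dx\,dy .
\]
Here $Y$ is smooth and supported in $x+y\le1/4$, its derivatives are bounded uniformly in $\sigma,\sigma'$, and $Y(0,0)=k^2|\hat\psi(k)|^2$. Write
\[
e^{-tE}Y=Y(0,0)\,\chi(x)\chi(y)\,e^{-\theta t(x+y)}+Q(x,y).
\]
For $t\ge0$ we have
\[
\int_0^\infty x^{\Delta-1}\chi(x)e^{-(\theta t\mp ir)x}dx=\Gamma(\Delta)(\theta t\mp ir)^{-\Delta}+O(R^{-\infty}).
\]
So the first term contributes $k^2\mathsf A_k|\hat\psi(k)|^2R^{-2\Delta}+O(R^{-\infty})$ to $c_k$. Note that $2\Delta=4k^2/\beta$.

The function $Q$ has bounded support. By \eqref{Eloc},
\[
|(x\partial_x)^i(y\partial_y)^jQ|\le C_{ij}(x+y)e^{-\theta t(x+y)/4}.
\]
Take a smooth dyadic partition of unity in $x$ and in $y$. Integration by parts and the exponential factor show that the piece $x\asymp x_0$, $y\asymp y_0$ contributes at most
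\[
C_l\,(x_0y_0)^\Delta(x_0+y_0)(1+Rx_0)^{-l}(1+Ry_0)^{-l}
\]
for every $l$. The sum of these bounds is $O(R^{-2\Delta-1})$.

At $t=0$ we may use the Taylor expansion of $Y$ to any order. The monomial $x^iy^j$ contributes a constant times $r^{-2\Delta-i-j}$, and the Taylor remainder is estimated in the same way as $Q$. This gives the complete expansion.

\emph{Step} 3: the case $k=0$. On $\mathcal N_0$, Theorem \ref{thmB} gives $\ka^2dM=\theta^{-1}W(x\sigma)\,x\,dx\,Z^0(d\sigma)$. The argument of Step 2 applies with one variable and with $\Delta$ replaced by $2$. The leading term is $\theta^{-1}\hat\psi(0)^2(\theta t-ir)^{-2}$. This completes the proof. \qed

\subsection{Concluding remarks}

1. Each nonzero rank has a factor $dx/x$ in $m^{p^+}\otimes m^{p^-}$, and $E$ and $\ka$ are nonconstant polynomials in this scale parameter. Hence, for all $\beta$, both the generator and the translations have absolutely continuous spectrum on the orthogonal complement of the constants. The dynamics is therefore mixing, and by Theorem \ref{thmB} it has no spectral gap.

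2. For $\beta=1,2,4$ one gets $\mathsf A_1=4,\,1,\,\pi/4$, and for $\beta=4$ also $\mathsf A_2=1/16$. All other amplitudes vanish in these cases. This agrees with the classical expansions of the pair correlation functions.

3. Theorem \ref{thmC} concerns the correlations smeared with a smooth test function. We have not proved the pointwise expansion of the pair correlation function.

4. The process $\Xi_t$ is defined as the limit of the circular dynamics. We do not prove that it coincides with the processes obtained from stochastic equations or Dirichlet forms in \cite{Os,Ts,Su}.

5. We expect a similar theory for the hard edge limit of the Heckman--Opdam Jacobi processes discussed in \cite{O25}, with $\Om$ replaced by a boundary of type $BC$.

\begin{thebibliography}{99}

\bibitem{AL} T. Assiotis, F. Li, Infinite-dimensional Dyson Brownian motion(s). arXiv:2609.26386.

\bibitem{AN1} T. Assiotis, J. Najnudel, The boundary of the orbital beta process. Moscow Math. J. 21 (2021), 659--694.

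\bibitem{AN2} T. Assiotis, J. Najnudel, Moments of C$\beta$E field partition function, $\Sine_\beta$ correlations and stochastic zeta. arXiv:2602.08739.

\bibitem{BF} T. H. Baker, P. J. Forrester, The Calogero--Sutherland model and generalized classical polynomials. Commun. Math. Phys. 188 (1997), 175--216.

\bibitem{BO} A. Borodin, G. Olshanski, Z-measures on partitions and their scaling limits. European J. Combin. 26 (2005), 795--834.

\bibitem{BH} P. Bourgade, J. Huang, Loop equations characterize random matrix statistics. arXiv:2607.07617.

\bibitem{CL} E. C\'epa, D. L\'epingle, Brownian particles with electrostatic repulsion on the circle: Dyson's model for unitary random matrices revisited. ESAIM Probab. Stat. 5 (2001), 203--224.

\bibitem{DM} L. Dumaz, M. Malvy, Long-range correlation of the $\Sine_\beta$ point process. arXiv:2603.15289.

\bibitem{Dy} F. J. Dyson, A Brownian-motion model for the eigenvalues of a random matrix. J. Math. Phys. 3 (1962), 1191--1198.

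\bibitem{Fo} P. J. Forrester, Log-Gases and Random Matrices. Princeton Univ. Press, 2010.

\bibitem{GK} D. M. Gangardt, A. Kamenev, Replica treatment of the Calogero--Sutherland model. Nuclear Phys. B 610 (2001), 578--594.

\bibitem{Go} S. M. Gorbunov, Gessel-type expansion for the circular $\beta$-ensemble and central limit theorem for the sine-$\beta$ process for $\beta\le2$. arXiv:2510.15172.

\bibitem{Ha} Z. N. C. Ha, Fractional statistics in one dimension: view from an exactly solvable model. Nuclear Phys. B 435 (1995), 604--636.

\bibitem{H81} F. D. M. Haldane, Effective harmonic-fluid approach to low-energy properties of one-dimensional quantum fluids. Phys. Rev. Lett. 47 (1981), 1840--1843.

\bibitem{H94} F. D. M. Haldane, Physics of the ideal semion gas: spinons and quantum symmetries of the integrable Haldane--Shastry spin chain. In: Correlation Effects in Low-Dimensional Electron Systems, Springer, 1994.

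\bibitem{Ke} S. V. Kerov, Anisotropic Young diagrams and Jack symmetric functions. Funct. Anal. Appl. 34 (2000), 41--51.

\bibitem{KOO} S. Kerov, A. Okounkov, G. Olshanski, The boundary of the Young graph with Jack edge multiplicities. Intern. Math. Res. Notices 1998, no. 4, 173--199.

\bibitem{KOV} S. Kerov, G. Olshanski, A. Vershik, Harmonic analysis on the infinite symmetric group. Invent. Math. 158 (2004), 551--642.

\bibitem{KS} R. Killip, M. Stoiciu, Eigenvalue statistics for CMV matrices: from Poisson to clock via random matrix ensembles. Duke Math. J. 146 (2009), 361--399.

\bibitem{KK} N. Kitanine, K. K. Kozlowski, J. M. Maillet, N. A. Slavnov, V. Terras, A form factor approach to the asymptotic behavior of correlation functions in critical models. J. Stat. Mech. (2011), P12010.

\bibitem{LPS} F. Lesage, V. Pasquier, D. Serban, Dynamical correlation functions in the Calogero--Sutherland model. Nuclear Phys. B 435 (1995), 585--603.

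\bibitem{Mac} I. G. Macdonald, Symmetric Functions and Hall Polynomials. 2nd ed., Oxford Univ. Press, 1995.

\bibitem{NV} J. Najnudel, B. Vir\'ag, Uniform point variance bounds in classical beta ensembles. Random Matrices Theory Appl. 10 (2021), no. 4.

\bibitem{OO1} A. Okounkov, G. Olshanski, Shifted Jack polynomials, binomial formula, and applications. Math. Res. Lett. 4 (1997), 69--78.

\bibitem{OO2} A. Okounkov, G. Olshanski, Asymptotics of Jack polynomials as the number of variables goes to infinity. Intern. Math. Res. Notices 1998, no. 13, 641--682.

\bibitem{O03} G. Olshanski, The problem of harmonic analysis on the infinite-dimensional unitary group. J. Funct. Anal. 205 (2003), 464--524.

\bibitem{O03b} G. Olshanski, Probability measures on dual objects to compact symmetric spaces and hypergeometric identities. Funct. Anal. Appl. 37 (2003), 281--301.

\bibitem{O21} G. Olshanski, Macdonald-level extension of beta ensembles and large-$N$ limit transition. Commun. Math. Phys. 385 (2021), 595--631.

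\bibitem{O25} G. Olshanski, Infinite-dimensional $q$-Jacobi Markov processes. arXiv preprint, February 2025.

\bibitem{Os} H. Osada, Infinite-dimensional stochastic differential equations related to random matrices. Probab. Theory Related Fields 153 (2012), 471--509.

\bibitem{QV} Y. Qu, B. Valk\'o, On the pair correlation function of the $\Sine_\beta$ process. arXiv:2509.15446.

\bibitem{Sp} H. Spohn, Interacting Brownian particles: a study of Dyson's model. In: Hydrodynamic Behavior and Interacting Particle Systems, Springer, 1987, 151--179.

\bibitem{Su} K. Suzuki, Curvature bound of Dyson Brownian motion. Commun. Math. Phys. (2025).

\bibitem{Ts} L.-C. Tsai, Infinite dimensional stochastic differential equations for Dyson's model. Probab. Theory Related Fields 166 (2016), 801--850.

\bibitem{VV} B. Valk\'o, B. Vir\'ag, Continuum limits of random matrices and the Brownian carousel. Invent. Math. 177 (2009), 463--508.

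\end{thebibliography}

\end{document}
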